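\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,natbib,enumerate,hyperref}

\newcommand{\dif}{\mathrm{d}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Pkonv}{\stackrel{\bP}{\longrightarrow}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}

\title{On the likelihood ratio test in Gaussian mixture models of growing dimension}
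\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the likelihood ratio statistic in Gaussian location mixtures with means in a ball of radius $R$ in $\bR^d$, when the data come from a finite mixture and $d$ grows with the sample size $n$. For a fixed number of fitted components we prove a high-dimensional form of Wilks' theorem. Whenever $d=o(n)$, the statistic divided by $d$ converges to a constant, which is determined by the ground state energy of a spherical spin glass. Each true component contributes $d$ degrees of freedom and each superfluous one contributes more than $2d$. For standard normal data the latter contribution is $\kappa(R)d$, with $\kappa$ explicit, and no true mixture gives more. For the non-parametric likelihood ratio we find three phases. On a logarithmic scale it grows like $n$ until $n=e^{R\sqrt d}$ and then decreases like $e^{2R\sqrt d}/n$. Beyond $n=e^{2R\sqrt d}$ it is of exact order $d^2$.
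\end{abstract}

\section{Introduction}

In a regular model, twice the log-likelihood gained by fitting $k$ unnecessary parameters is about $k$. This consequence of Wilks' theorem underlies the calibration of likelihood ratio tests (LRT) and the penalties used in model selection. It fails for the number of components of a mixture, and finding its replacement is a long-standing problem; see \citet{mclachlan2000}.

We consider Gaussian location mixtures. Let $\phi$ be the standard normal density on $\bR^d$, let $\Theta\subseteq\bR^d$, and for a distribution $g$ on $\Theta$ put
\[
f_g(x)\coloneqq\int_\Theta\phi(x-\theta)\,\dif g(\theta).
\]
Write $\cG_K$ for the distributions on $\Theta$ with at most $K$ atoms and $\cG_\infty$ for all distributions on $\Theta$. Given an i.i.d.\ sample $X_1,\dots,X_n$ from $f_{g_0}$ with log-likelihood $\ell_n(f)\coloneqq\sum_i\log f(X_i)$, define
\begin{equation}\label{eq:LRT}
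L_n(K)\coloneqq\sup_{g\in\cG_K}\ell_n(f_g)-\ell_n(f_{g_0}),\qquad K\in\{1,2,\dots,\infty\}.
\end{equation}
The LRT statistic for $J$ against $K$ components is $2\{L_n(K)-L_n(J)\}$, and $L_n(\infty)$ is the non-parametric LRT statistic for the simple null $g_0$.

For fixed $d$ much is known. \citet{hartigan1985} showed that $L_n(2)$ diverges at a normal null when $\Theta=\bR$. For bounded $\Theta$ and finite $K$ the limit is the squared supremum of a Gaussian process \citep{dacunha1999,chen2001,liu2003}; see \citet{kasahara2019} for multivariate normal mixtures. \citet{azais2009} treated $K=\infty$ when $g_0$ is a point mass. \citet{zhang2025} then proved that, for bounded $\Theta$, the statistic $L_n(\infty)$ has a tight limit exactly when $g_0$ is finitely discrete. In that case the non-parametric maximum likelihood estimator also converges at a parametric rate \citep{zhang2026} and has a stochastically bounded number of atoms \citep{han2026}.

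These results say neither how large the limits are when $d$ is large, nor how many observations are needed before they apply. For other models the corresponding questions have precise answers; see \citet{portnoy1988} for exponential families and \citet{sur2019} for logistic regression. For mixtures with a fixed number of components, the optimal rate of density estimation is known to be $\sqrt{d/n}$ \citep{doss2023}. To our knowledge, however, the first-order behavior of the LRT in growing dimension has not been determined, even for one against two components. The classical guide is a rule that \citet{wolfe1971} drew from simulations with an unknown common covariance matrix: use a chi-square law with \emph{twice} the number of added parameters, not counting the weights.

This paper answers both questions when $\Theta$ is a ball. For finite $K$ we find the limit of $L_n(K)/d$ under the sole condition $d=o(n)$. A superfluous component always gains more than Wolfe's rule allows, and we identify the largest possible gain. For $K=\infty$ the statistic turns out not to be monotone in $n$. It settles at order $d^2$, but only after about $e^{2R\sqrt d}$ observations.

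The finite $K$ result rests on a link between overfitted mixtures and spherical spin glasses. Related links are known for the likelihood in tensor PCA \citep{richard2014} and for projection pursuit with $n$ proportional to $d$ \citep{montanari2024}. See also \citet{ghosh2026} for a view of non-parametric mixture likelihoods from statistical mechanics.

\section{Main results}\label{sec:main}

We work in the following model, where $|\cdot|$ is the Euclidean norm and $B_d\coloneqq\{\theta\in\bR^d:|\theta|\le R\}$.

\begin{enumerate}
\item[(GM)] $\Theta=B_d$ for a fixed $R>0$, and $d=d_n\to\infty$. The true mixing distribution is $g_0=\sum_{j=1}^J\pi_j\delta_{\mu_j}$. The weights $\pi_j>0$ and the distinct points $\mu_j\in\bR^J$ are fixed, $|\mu_j|<R$, and $\bR^J$ is identified with the first $J$ coordinates of $\bR^d$.
\end{enumerate}

By rotational invariance, (GM) covers every true mixture with interior atoms whose weights and inner products $\ip{\mu_i}{\mu_j}$ do not depend on $d$. For $r>0$ define
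\begin{equation}\label{eq:kappa}
\nu(r)\coloneqq\frac{r^2(e^{r^2}-1)}{e^{r^2}-1-r^2},\qquad
\kappa(r)\coloneqq\min_{u>0}\,\{\nu(r)+u\}\frac{\log(1+u)}{u}.
\end{equation}
Both functions are strictly increasing and tend to $2$ as $r\to0$, and $\kappa(r)\sim2\log r$ as $r\to\infty$. For example, $\kappa(1)\approx2.34$, $\kappa(2)\approx3.34$ and $\kappa(3)\approx4.42$.

\begin{theorem}\label{thm:MAIN}
Assume (GM) and $d/n\to0$. Fix $m\ge0$ and let $K=J+m$. Then
\[
\frac{2L_n(K)}{d}\Pkonv J+\Delta_m,
\]
where $\Delta_0=0$ and, for $m\ge1$, the constant $\Delta_m=\Delta_m(g_0,R)$ is defined in \eqref{eq:Delta} below.
\begin{enumerate}
\item With $R_0^2\coloneqq R^2-\min_j|\mu_j|^2$, we have $m\kappa(R_0)\le\Delta_m\le m\kappa(R)$. In particular $\Delta_m=m\kappa(R)$ if one of the $\mu_j$ is zero.
\item For every $g_0$, the constant $\Delta_1$ is given by the variational formula \eqref{eq:Delta1}.
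\end{enumerate}
\end{theorem}

For standard normal data the theorem reads
\[
2L_n(K)=\{1+(K-1)\kappa(R)\}\,d+o_\bP(d).
\]
The condition $d/n\to0$ is already needed to estimate a single normal mean consistently. The non-parametric statistic behaves very differently.

\begin{theorem}\label{thm:NP}
Assume (GM) and $(\log n)/\sqrt d\to\lambda\in(0,\infty]$.
\begin{enumerate}
\item We have
\[
\frac{\log L_n(\infty)}{\sqrt d}\Pkonv
\begin{cases}
\lambda,&0<\lambda\le R,\\
2R-\lambda,&R\le\lambda\le2R,\\
0,&\lambda\ge2R.
\end{cases}
\]
\item If $\lambda>2R$, then $L_n(\infty)/d^2$ and $d^2/L_n(\infty)$ are both bounded in probability.
\end{enumerate}
\end{theorem}

Section~\ref{sec:Delta} describes $\Delta_m$, Section~\ref{sec:test} gives the consequences for choosing the number of components, and Section~\ref{sec:NP} explains the three phases. All proofs are in the supplement.

\subsection{The gain from superfluous components}\label{sec:Delta}

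Put $f_0\coloneqq f_{g_0}$ and $p\coloneqq d-J$, and write $\|\cdot\|$ for the norm of $L_2(f_0)$. Split $x=(y,z)$ and $\theta=(a,b)$, with $y,a\in\bR^J$. Under $f_0$ the vector $z$ is standard normal and independent of $y$. The likelihood ratio of one component is
\[
\psi_\theta(x)\coloneqq\frac{\phi(x-\theta)}{f_0(x)}=\psi_a(y)\,e^{\ip bz-|b|^2/2}.
\]
The span of the functions $\psi_{\mu_j}$ and $\partial_{\theta_k}\psi_\theta|_{\theta=\mu_j}$ contains the constants and the scores of the $J$-component model. Let $\psi_\theta^\perp$ be the residual of $\psi_\theta$ after projection onto this span. Then
\begin{equation}\label{eq:resid}
\psi_\theta^\perp(x)=\psi_a^{(0)}(y)+\psi_a^{(1)}(y)\ip bz+\psi_a(y)\big\{e^{\ip bz-|b|^2/2}-1-\ip bz\big\}.
\end{equation}
Here $\psi^{(1)}_a$ is the residual of $\psi_a$ from the span of the $\psi_{\mu_j}$, and $\psi^{(0)}_a$ is its residual from the span of these functions and their first derivatives in $a$. With $\zeta(t)\coloneqq e^t-1-t$,
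\begin{equation}\label{eq:cov}
\int\psi^\perp_\theta\psi^\perp_{\theta'}f_0=k_0(a,a')+k_1(a,a')\ip b{b'}+k_2(a,a')\,\zeta(\ip b{b'}),
\end{equation}
where $k_0,k_1,k_2$ are the $L_2(f_0)$ inner products of the functions $\psi^{(0)}_a$, $\psi^{(1)}_a$ and $\psi_a$, respectively. Note that $k_2>0$.

Let $\St(p,k)$ be the set of $p\times k$ matrices with orthonormal columns. For a function $F$ on $\bR^{J+k}$ and $U\in\St(p,k)$, put $F_U(x)\coloneqq F(y,U^\top z)$. Let $\bG$ be the centered Gaussian process on $L_2(f_0)$ with $\bE[\bG(F)\bG(F')]=\mathrm{Cov}_{f_0}(F,F')$. Define
\[
\cE(F)\coloneqq\lim_{p\to\infty}\frac1{\sqrt p}\,\bE\sup_{U\in\St(p,k)}\bG(F_U)
\]
whenever the limit exists, and
\begin{equation}\label{eq:Delta}
\Delta_m\coloneqq\sup\Big\{\cE(s)^2:\ s=\sum_{l=1}^mw_l\psi^\perp_{\theta_l},\ w_l\ge0,\ \theta_l\in B_{J+m},\ \|s\|=1\Big\}.
\end{equation}
Lemma~\ref{lem:exist} shows that the limits in \eqref{eq:Delta} exist.

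For $m=1$ and $|b|=r$, the process $u\mapsto\bG((\psi_\theta^\perp)_u)$ is a Gaussian field on the unit sphere of $\bR^p$. Its covariance is $\xi_{a,r}(\ip u{u'})$, where
\[
\xi_{a,r}(q)\coloneqq k_0(a,a)+k_1(a,a)r^2q+k_2(a,a)\zeta(r^2q).
\]
Such a field is the Hamiltonian of a spherical mixed spin glass \citep{crisanti1992}. Its normalized maximum converges to
\begin{equation}\label{eq:CS}
\cQ(\xi)\coloneqq\frac12\inf_\omega\Big\{\xi'(0)\omega(0)+\int_0^1\Big(\xi''(q)\omega(q)+\frac1{\omega(q)}\Big)\dif q\Big\},
\end{equation}
where $\omega$ ranges over the positive, non-increasing, concave functions on $[0,1]$. Hence
\begin{equation}\label{eq:Delta1}
\Delta_1=\sup_{r>0,\ |a|^2+r^2\le R^2}\frac{\cQ(\xi_{a,r})^2}{\xi_{a,r}(1)}.
\end{equation}
When $a$ is a true atom, $k_0$ and $k_1$ vanish and the ratio equals $\kappa(r)$. For small $r$ only the quadratic term of $\zeta$ matters. The maximum is then the top eigenvalue of a Wigner matrix, which produces Wolfe's factor $2$. The higher-order terms account for the excess $\kappa(r)-2$.

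\subsection{Consequences for testing and order selection}\label{sec:test}

For a fixed $\bar K>J$ and a penalty $c_*>0$ per parameter, let $\hat K$ maximize
\[
2\sup_{g\in\cG_K}\ell_n(f_g)-c_*K(d+1)
\]
over $K\le\bar K$. AIC corresponds to $c_*=2$.

\begin{corollary}\label{cor:test}
Assume (GM) and $d/n\to0$, and fix $m\ge1$.
\begin{enumerate}
\item Consider the LRT of $J$ against $J+m$ components. If the critical value is at most $(2+o(1))md$, the probability of false rejection tends to one. If it is $(\kappa(R)+\delta)md$ with $\delta>0$ fixed, this probability tends to zero.
\item If $c_*>\kappa(R)$, then $\bP(\hat K=J)\to1$. If $c_*<\kappa(R_0)$, then $\bP(\hat K>J)\to1$.
\end{enumerate}
\end{corollary}

Thus chi-square calibration by a parameter count or by Wolfe's rule, and order selection by AIC, fail at every $g_0$. The value $\kappa(R)$ is the exact threshold for a penalty to be consistent at all $g_0$.

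\subsection{The non-parametric likelihood ratio test}\label{sec:NP}

An atom of norm $R$ that points towards $X_i$ has likelihood ratio about $e^{R\sqrt d}$ at $X_i$. A fixed number of such atoms has no effect on the scale of Theorem~\ref{thm:MAIN}, but the non-parametric model can use one for each observation. Spreading a mass $w$ over $N$ of them multiplies the likelihood of $N$ observations by about $we^{R\sqrt d}/N$ each. The cost in log-likelihood at the remaining observations is only of order $nw^2$. Balancing the two effects gives $N\approx\min(n,e^{2R\sqrt d}/n)$, which explains the first two phases.

The matching upper bound and the order $d^2$ come from a moment comparison inequality in the spirit of Lemma~2.1 of \citet{zhang2025}. In the version needed here, Lemma~\ref{lem:MCL}, the dimension enters only through a factor $\sqrt d$.

\section{Conclusions and discussion}

In growing dimension, the degrees of freedom of an overfitted Gaussian mixture are described by an optimization problem over a random field. They exceed twice the number of added parameters and depend on the size of the parameter space. For the non-parametric LRT, the behavior described by the fixed-dimensional theory at finitely discrete nulls cannot set in before $n$ reaches $e^{(2R+o(1))\sqrt d}$.

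Several questions remain open. Theorem~\ref{thm:MAIN} is a first-order result, and tests of exact size would require the fluctuations of $L_n(K)$. When $m\ge2$ and no true atom is at the origin, we have bounds on $\Delta_m$ but no closed form. We have not identified the constant in front of $d^2$ in Theorem~\ref{thm:NP}, and we have not treated unknown covariance matrices. It would also be useful to know how much of the gain $\kappa(R)d$ is found by the EM algorithm.

\section{Supplement}

\subsection{Notation and preliminary results}

The constants $C,c>0$ may change from line to line and never depend on $n$ or $d$. We write $\chi(g)\coloneqq\|f_g/f_0-1\|$ and $\bG_n(F)\coloneqq n^{-1/2}\sum_i\{F(X_i)-\bE F(X_i)\}$. For a function $\Psi$ on a ball, $\|\Psi\|_{C^k}$ is the supremum of the operator norms of its derivatives of orders $0,\dots,k$. For matrices, $|\cdot|$ is the Frobenius norm.

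Since $\psi_\theta(x)=e^{\ip\theta x-|\theta|^2/2}/\sum_j\pi_je^{\ip{\mu_j}y-|\mu_j|^2/2}$, we have
\begin{equation}\label{eq:env}
\Big|\log\frac{f_g}{f_0}(x)\Big|\le C(1+|x|),\qquad
|\partial_{v_1}\cdots\partial_{v_k}\psi_\theta(x)|\le Ce^{\ip\theta x+R|y|}\prod_{i=1}^k(1+|\ip{v_i}x|)
\end{equation}
for every $g$, and for derivatives in $\theta$ along vectors with $|v_i|\le1$, $0\le k\le4$. In particular, every fixed moment of these derivatives under $f_0$ is bounded uniformly in $\theta$, the $v_i$ and $d$.

For fixed $d$, inequalities similar to the next one are due to \citet{gassiat2014} and \citet{zhang2025}. The auxiliary polynomial $P_0$ is adapted from the latter paper.

\begin{lemma}\label{lem:MCL}
For each $d\ge J$ there is a set $\cP$ of at most $Cd$ polynomials $e$ on $\bR^d$ with
\[
\int ef_0=0,\qquad\int e^4f_0\le C,\qquad|e(x)|\le C(d+|x|)^C,
\]
such that the following holds. Put $\cM(g)\coloneqq\max_{e\in\cP}|\int ef_g|$. For every distribution $g$ on $B_d$ and every $\Psi\in C^2(B_d)$,
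\[
\Big|\int\Psi\,\dif(g-g_0)\Big|\le C\sqrt d\,\cM(g)\|\Psi\|_{C^2},\qquad\cM(g)\le C\chi(g).
\]
\end{lemma}

\begin{proof}
Define
\[
A_j(a)\coloneqq1-\Big(1-\prod_{i\ne j}\frac{|a-\mu_i|^2}{|\mu_j-\mu_i|^2}\Big)^2,\qquad
P_0(\theta)\coloneqq\prod_{j=1}^J|a-\mu_j|^2+|b|^2 .
\]
Then $A_j(\mu_i)=\mathbf 1_{\{i=j\}}$ and $\nabla A_j(\mu_i)=0$. Also, $P_0$ vanishes on the support of $g_0$, and $\min_j|\theta-\mu_j|^2\le CP_0(\theta)$. The polynomial
\[
I(\theta)\coloneqq\sum_jA_j(a)\{\Psi(\mu_j)+\ip{\nabla\Psi(\mu_j)}{\theta-\mu_j}\}
\]
has the same value and gradient as $\Psi$ at each $\mu_j$, and $\|I\|_{C^2}\le C\|\Psi\|_{C^2}$. Taylor's theorem at the nearest $\mu_j$ gives $|\Psi-I|\le C\|\Psi\|_{C^2}P_0$. Hence
\[
\Big|\int\Psi\,\dif(g-g_0)\Big|\le C\sqrt d\,\|\Psi\|_{C^2}\max_P\Big|\int P\,\dif(g-g_0)\Big|,
\]
where $P$ ranges over $P_0/\sqrt d$, the $A_j$, and the coordinates of $A_j(a)(\theta-\mu_j)$.

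For each such $P$, replace monomials by Hermite polynomials to obtain $\tilde P$ with $\int\tilde P(x)\phi(x-\theta)\dif x=P(\theta)$. Put $e\coloneqq\tilde P-\int P\dif g_0$, so that $\int ef_g=\int P\dif(g-g_0)$. Each $e$ has one of the forms
\[
Q(y),\qquad Q(y)z_k,\qquad\{Q(y)+|z|^2-p\}/\sqrt d,
\]
with $Q$ from a fixed finite set of polynomials. This gives the stated bounds on $e$. The bound on $\cM(g)$ follows from the Cauchy--Schwarz inequality.
\end{proof}

We also use the following standard chaining bound.

\begin{lemma}\label{lem:chain}
Let $F_t$ depend continuously on $t$, where $t$ ranges over a subset of a ball of radius $C$ in a Euclidean space of dimension at most $Cd$. Suppose that
\[
\bE|F_t(X_1)-F_{t'}(X_1)|^k\le k!\,\sigma^2\beta^{k-2}|t-t'|^k\qquad\text{for all }k\ge2 .
\]
Then, for $\rho>0$,
\[
\bE\sup_{|t-t'|\le\rho}|\bG_n(F_t-F_{t'})|\le C\sqrt\rho\,\big(\sigma\sqrt d+\beta d/\sqrt n\big).
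\]
The same holds for $\bG$ without the second term, assuming only the case $k=2$.
\end{lemma}

\begin{proof}
For $j\ge1$, a net of mesh $C2^{-j}$ needs at most $e^{Cdj}$ points. By Bernstein's inequality and Lemma~2.2.10 of \citet{vdvw1996}, the expected maximum over pairs of points from the $j$th and $(j+1)$th nets at distance $O(2^{-j})$ is at most $C2^{-j}(\sigma\sqrt{dj}+\beta dj/\sqrt n)$. Sum over the $j$ with $2^{-j}\le C\rho$. The Gaussian case is the same.
\end{proof}

\subsection{A quadratic expansion in growing dimension}\label{sec:exp}

Until the end of Section~\ref{sec:proofMAIN} we assume $d/n\to0$ and put
\[
D\coloneqq J+K,\qquad\eps\coloneqq\sqrt{d/n},\qquad T\coloneqq\{\log(1/\eps)\}^{3/4}.
\]
For all $C,c>0$ we then have $\eps e^{CT}\to0$ and $\eps^{-C}e^{-cT^2}\to0$. Matrices $U$ range over $\St(p,K)$, and $x_U\coloneqq(y,U^\top z)\in\bR^D$.

The $b$-parts of the atoms of any $g\in\cG_K$ span at most $K$ dimensions. Therefore $f_g/f_0=(f_\gamma/f_0)_U$ for some $U$ and some $\gamma$ on $B_D$ with at most $K$ atoms. Every such pair $(\gamma,U)$ arises in this way. So
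\begin{equation}\label{eq:red}
\frac{L_n(K)}d=\sup_\gamma\cL_n(\gamma),\qquad
\cL_n(\gamma)\coloneqq\frac1d\sup_U\sum_{i=1}^n\log\Big(\frac{f_\gamma}{f_0}\Big)_U(X_i).
\end{equation}

For $F$ on $\bR^D$ write $\bar F\coloneqq\eta F$, where $\eta(x)\coloneqq\min\{1,(2-|x|/T)_+\}$. Call a family $F_\theta$, indexed by a fixed compact convex subset of a Euclidean space, \emph{regular} if $|F_\theta|+|\nabla_xF_\theta|+|\nabla_\theta F_\theta|\le Ce^{C|x|}$. Partial derivatives of $\psi_\theta$, $\theta\in B_D$, form regular families, as do products of two such derivatives.

\begin{lemma}\label{lem:trunc}
Let $F_\theta$ be a regular family and $F$ one of its members. For large $n$:
\begin{enumerate}[(i)]
\item $\bE\sup_{\theta,U}|\bG_n((\bar F_\theta)_U)|\le C\sqrt d$.
\item $\bE\sup_{|U-U'|\le\rho}|\bG_n(\bar F_U-\bar F_{U'})|\le C\sqrt{\rho d}$. The same holds for $\bG$, with $\bar F$ or with $F$.
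\item $\bE\sup_U|\bG(F_U-\bar F_U)|=o(\sqrt d)$.
\item $\sup_U\sum_i(|(X_i)_U|-T/2)_+=o_\bP(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tau\in[0,1]$ put $x_\tau\coloneqq(1-\tau)x_U+\tau x_{U'}$. Under $f_0$ we have $\bP(|x_\tau|>t)\le Ce^{-ct^2}$ and $\bE|(U-U')^\top z|^k\le(C\sqrt k\,|U-U'|)^k$. Moreover,
\[
|\bar F_\theta(x_U)-\bar F_{\theta'}(x_{U'})|\le C\big(|\theta-\theta'|+|(U-U')^\top z|\big)\int_0^1e^{C|x_\tau|}\mathbf 1_{\{|x_\tau|\le2T\}}\dif\tau .
\]
In the $k$th moment, bound $k-2$ copies of the integral by $e^{2CT}$ and apply the Cauchy--Schwarz inequality to the rest. This shows that Lemma~\ref{lem:chain} applies with $\sigma=C$ and $\beta=Ce^{CT}$. As $\beta d/\sqrt n=C\eps e^{CT}\sqrt d=o(\sqrt d)$, we obtain (i) and (ii) for $\bG_n$. For $\bG$ only second moments are needed. The same calculation gives $\sigma=C$ for $F$ and $\bar F$, and $\sigma=Ce^{-cT^2}$ for $F-\bar F$. This proves the rest of (ii), and (iii).

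For (iv), let $v(x)\coloneqq(|x|-T/2)_+$. The increment $v_U-v_{U'}$ is bounded by $|(U-U')^\top z|$ and vanishes unless $\max(|x_U|,|x_{U'}|)>T/2$. Its $k$th absolute moment is therefore at most $(C\sqrt k\,|U-U'|)^ke^{-cT^2}$. For every $\beta>0$ we have $(C\sqrt k)^k\le k!\,\beta^ke^{C'/\beta^2}$. So Lemma~\ref{lem:chain} applies with $\beta=C''/T$ and $\sigma=Ce^{-cT^2/4}$, for $C''$ large. The expectation of the supremum in (iv) is then at most $C(ne^{-cT^2}+\sqrt{nd}\,e^{-cT^2/4}+d/T)=o(d)$.
\end{proof}

Let $\|\cdot\|_*$ be the norm of the dual of $C^3(B_D)$. For $\Lambda$ in this dual define
\[
s_\Lambda(x)\coloneqq\Lambda(\theta\mapsto\psi_\theta(x)),\qquad
Z_n(\Lambda)\coloneqq\frac1{\sqrt d}\sup_U\bG_n((\bar s_\Lambda)_U).
\]
Then $|s_\Lambda|+|\nabla s_\Lambda|\le C\|\Lambda\|_*e^{C|x|}$. Since $\Lambda$ commutes with $\bG_n$, Lemma~\ref{lem:trunc}(i) applied to the derivatives of $\psi_\theta$ gives
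\begin{equation}\label{eq:Lip}
|Z_n(\Lambda)-Z_n(\Lambda')|\le W_n\|\Lambda-\Lambda'\|_*\quad\text{for all }\Lambda,\Lambda',\qquad\text{where }\bE W_n\le C .
\end{equation}
For a distribution $\gamma\ne g_0$ on $B_D$ put $\Lambda_\gamma\coloneqq(\gamma-g_0)/\chi(\gamma)$. By Lemma~\ref{lem:MCL} in dimension $D$, the $\Lambda_\gamma$ are bounded in the dual of $C^2(B_D)$. By the Arzel\`a--Ascoli theorem, they form a totally bounded set for $\|\cdot\|_*$.

\begin{proposition}\label{pro:exp}
Fix $A>0$. Uniformly over all distributions $\gamma\neq g_0$ on $B_D$ with $\tau\coloneqq\chi(\gamma)/\eps\le A$,
\[
\cL_n(\gamma)=\tau Z_n(\Lambda_\gamma)-\tau^2/2+o_\bP(1).
\]
\end{proposition}

\begin{proof}
Put $h\coloneqq f_\gamma/f_0-1=\chi(\gamma)s_{\Lambda_\gamma}$, so that $|h|\le C\eps e^{C|x|}$. By \eqref{eq:env}, $(1-\eta)|\log(1+h)|\le C(|x|-T/2)_+$. On the support of $\eta$ we have $|h|\le C\eps e^{CT}\to0$. Since $n\eps^3e^{CT}=o(d)$, a Taylor expansion and Lemma~\ref{lem:trunc}(iv) give, uniformly in $\gamma$ and $U$,
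\[
\sum_i\log(1+h_U(X_i))=\sum_i(\eta h)_U(X_i)-\frac12\sum_i(\eta h^2)_U(X_i)+o_\bP(d).
\]
As $\int hf_0=0$, we have $n|\int\eta hf_0|\le Cn\eps e^{-cT^2}=o(d)$. Similarly, $n\int\eta h^2f_0=d\tau^2+o(d)$. Finally,
\[
h^2=\iint\psi_\theta\psi_{\theta'}\,\dif(\gamma-g_0)(\theta)\,\dif(\gamma-g_0)(\theta').
\]
Apply Lemma~\ref{lem:MCL} in each variable, and then Lemma~\ref{lem:trunc}(i). This yields
\[
\sqrt n\sup_{\gamma,U}|\bG_n((\eta h^2)_U)|=O_\bP(\eps^2\sqrt{nd})=o_\bP(d).
\]
Hence the sum equals $\sqrt n\,\bG_n(\bar h_U)-d\tau^2/2+o_\bP(d)$. Take the supremum over $U$.
\end{proof}

Next we describe the directions from which $g_0$ can be approached; compare \citet{dacunha1999}. Write $\partial_v\delta_\mu$ for the functional $\Psi\mapsto\partial_v\Psi(\mu)$. Let $\cT$ be the span of the $\delta_{\mu_j}$ and $\partial_v\delta_{\mu_j}$, $v\in\bR^D$, and put
\[
\cC\coloneqq\Big\{\Lambda=\Lambda_0+\sum_{l=1}^mw_l\delta_{\theta_l}:\ \Lambda_0\in\cT,\ w_l\ge0,\ \theta_l\in B_D,\ \Lambda(1)=0\Big\}.
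\]

\begin{lemma}\label{lem:cone}
Let $\gamma$ range over the distributions on $B_D$ with at most $K=J+m$ atoms.
\begin{enumerate}[(i)]
\item $\inf_{\Lambda\in\cC}\|\gamma-g_0-\Lambda\|_*=o(\chi(\gamma))$ uniformly as $\chi(\gamma)\to0$.
\item For each $\Lambda\in\cC$ there are such distributions $\gamma_t$ with $\|\gamma_t-g_0-t\Lambda\|_*=O(t^2)$ as $t\downarrow0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\chi=\chi(\gamma)$ and fix a small $\rho>0$. Let $\gamma_j$ be the restriction of $\gamma$ to the ball of radius $\rho$ around $\mu_j$. Lemma~\ref{lem:MCL}, applied to $P_0$, gives $\int\min_j|\theta-\mu_j|^2\dif\gamma\le C\chi$. Applied to $A_j$ and $A_j(a)(\theta-\mu_j)$, it then shows that $\gamma_j$ has mass $\pi_j'=\pi_j+O_\rho(\chi)$ and barycenter $\mu_j'=\mu_j+O_\rho(\chi)$. In particular, for small $\chi$, $\gamma_j$ has $n_j\ge1$ atoms.

The matrix $\int(\theta-\mu_j')(\theta-\mu_j')^\top\dif\gamma_j$ has rank at most $n_j-1$ and trace at most $C\chi$. Write it as $\sum_{l<n_j}\lambda_{jl}v_{jl}v_{jl}^\top$ with unit vectors $v_{jl}$ and $\lambda_{jl}\ge0$. Expand first around $\mu_j'$ and then around $\mu_j$. In the norm $\|\cdot\|_*$ this gives
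\[
\gamma_j=\pi'_j\delta_{\mu_j}+\pi_j'\partial_{\mu_j'-\mu_j}\delta_{\mu_j}+\frac12\sum_{l<n_j}\lambda_{jl}\,\partial^2_{v_{jl}}\delta_{\mu_j}+O(\rho\chi)+O_\rho(\chi^2).
\]
Further,
\[
\tfrac12\partial_v^2\delta_\mu=\rho^{-2}(\delta_{\mu+\rho v}-\delta_\mu-\rho\,\partial_v\delta_\mu)+O(\rho).
\]
Up to an error $O(\rho\chi)+O_\rho(\chi^2)$, we can thus replace $\gamma_j$ by an element of $\cT$ plus $n_j-1$ non-negative point masses in $B_D$, with the same total mass. Together with the atoms of $\gamma$ outside the $J$ balls, this uses at most $K-J=m$ point masses. Let $\chi\to0$ and then $\rho\to0$.

(ii) If $\Lambda_0=\sum_j(\alpha_j\delta_{\mu_j}+\partial_{v_j}\delta_{\mu_j})$, take $\gamma_t=\sum_j(\pi_j+t\alpha_j)\delta_{\mu_j+tv_j/\pi_j}+t\sum_lw_l\delta_{\theta_l}$.
\end{proof}

\subsection{The Gaussian limit}

For $\Lambda\in\cC$ we can write
\begin{equation}\label{eq:dec}
s_\Lambda=t+\sum_{l=1}^mw_l\psi^\perp_{\theta_l},\qquad\theta_l=(a_l,b_l),
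\end{equation}
where $t$ is a centered element of $\{s_{\Lambda_0}:\Lambda_0\in\cT\}$. Every function of this form arises from some $\Lambda\in\cC$. The next proof is the superadditivity argument of \citet{guerra2002}.

\begin{lemma}\label{lem:exist}
For $\Lambda\in\cC$ there is a convex function $\xi$ on $\bR^{K\times K}$ with
\[
\bE\big[\bG((s_\Lambda)_U)\,\bG((s_\Lambda)_{U'})\big]=\xi(U^\top U').
\]
The limit $\cE(s_\Lambda)$ exists and is finite.
\end{lemma}

\begin{proof}
The function $t$ is affine in $z$, and is uncorrelated with the residuals for all $U,U'$. By \eqref{eq:cov}, $\xi(Q)$ is an affine function of $Q$ plus
\[
\sum_{l,l'}w_lw_{l'}k_2(a_l,a_{l'})\,\zeta(b_l^\top Qb_{l'}).
\]
This is convex, because $\zeta$ is convex on $\bR$ and the coefficients are non-negative.

Let $E_p\coloneqq\sqrt p\,\bE\sup_{U\in\St(p,K)}\bG((s_\Lambda)_U)$, and let $p=p_1+p_2$ with $p_1,p_2\ge K$. For $U_i\in\St(p_i,K)$, stacking $\sqrt{p_1/p}\,U_1$ and $\sqrt{p_2/p}\,U_2$ gives some $U\in\St(p,K)$. By convexity,
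\[
p\,\xi(U^\top U')\le p_1\xi(U_1^\top U_1')+p_2\xi(U_2^\top U_2'),
\]
with equality if $U=U'$. Slepian's inequality gives $E_p\ge E_{p_1}+E_{p_2}$. Lemma~\ref{lem:trunc}(ii) gives $E_p\le Cp$. By Fekete's lemma, $E_p/p$ converges.
\end{proof}

\begin{lemma}\label{lem:univ}
For each $\Lambda\in\cC$ we have $Z_n(\Lambda)\Pkonv\cE(s_\Lambda)$.
\end{lemma}

\begin{proof}
We use Lindeberg's method with a smoothed maximum, as in \citet{chatterjee2006}. Put $F\coloneqq s_\Lambda$. By Lemma~\ref{lem:exist}, Lemma~\ref{lem:trunc}(iii) and Gaussian concentration,
\[
d^{-1/2}\sup_U\bG(\bar F_U)\Pkonv\cE(F).
\]
Fix $\rho\in(0,1)$ and $A\ge1$. Let $\mathcal N$ be a $\rho$-net of $\St(p,K)$ with at most $(C/\rho)^{Kd}$ points. With $\vartheta\coloneqq A\sqrt d$, define
\[
\Phi(v)\coloneqq\frac1{\vartheta\sqrt d}\log\sum_{U\in\mathcal N}e^{\vartheta v_U},\qquad v\in\bR^{\mathcal N}.
\]
Let $v$ be either $(\bG_n(\bar F_U))_U$ or $(\bG(\bar F_U))_U$. By Lemma~\ref{lem:trunc}(ii), $\Phi(v)$ differs from $d^{-1/2}$ times the supremum over all $U$ by at most $C\sqrt\rho+CA^{-1}\log(C/\rho)$ in $L_1$. We will let $A\to\infty$ and then $\rho\to0$. It therefore suffices to show that $\bE\varphi(\Phi(v))$ differs by $o(1)$ between the two choices of $v$, for every bounded $\varphi$ with three bounded derivatives.

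Let $\langle\cdot\rangle_v$ denote the average over $\mathcal N$ with weights proportional to $e^{\vartheta v_U}$. The third derivative of $\varphi\circ\Phi$ at $v$ in direction $w$ is at most $CA^2\sqrt d\,\langle|w_U|^3\rangle_v$ in absolute value. For $\tau\in[0,1]$, Jensen's inequality gives
\[
\langle|w_U|^3\rangle_{v+\tau w}\le\langle|w_U|^3e^{\vartheta|w_U|}\rangle_v\,\langle e^{\vartheta|w_U|}\rangle_v .
\]
Now replace the summands $w=n^{-1/2}(\bar F_U(X_i)-\bE\bar F_U(X_i))_U$, one at a time, by independent centered Gaussian vectors with the same covariance. In each step, $w$ is independent of the sum $v$ of the other terms. For either kind of summand, the expectation of the right-hand side above is at most
\[
\max_U\big(\bE|w_U|^6e^{2\vartheta|w_U|}\big)^{1/2}\,\max_U\big(\bE e^{2\vartheta|w_U|}\big)^{1/2}\le Cn^{-3/2}.
\]
Here we used that $\bar F$ has bounded sixth moment and $\vartheta n^{-1/2}\sup|\bar F|\le CA\eps e^{CT}\to0$. The first- and second-order Taylor terms have equal expectations for the two kinds of summand. So the total error over the $n$ steps is $O(A^2\sqrt d\cdot n^{-1/2})=O(A^2\eps)=o(1)$.
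\end{proof}

\subsection{Evaluation of the constant}

The upper bound on $\Delta_m$ is a one-step version of the bound of \citet{guerra2003}. Convexity of $\xi$ allows a direct proof for any number of superfluous components.

\begin{lemma}\label{lem:upper}
For $m\ge1$ we have $\Delta_m\le m\kappa(R)$.
\end{lemma}

\begin{proof}
Let $s=\sum_lw_l\psi^\perp_{\theta_l}$ with $\theta_l\in B_{J+m}$. Remove from $s$ the terms $\psi^{(0)}_{a_l}(y)$ in \eqref{eq:resid}. This leaves $\cE(s)$ unchanged and does not increase $\|s\|$. If nothing remains, then $\cE(s)=0$. Otherwise rescale so that $\|s\|=1$. The covariance function is now
\[
\xi(Q)=\sum_{l,l'}w_lw_{l'}\big\{k_1(a_l,a_{l'})\,b_l^\top Qb_{l'}+k_2(a_l,a_{l'})\,\zeta(b_l^\top Qb_{l'})\big\},\qquad Q\in\bR^{m\times m},
\]
with $\xi(I)=1$. Its gradient at $I$ is $V\coloneqq\int\nabla_zs\,\nabla_zs^\top f_0$, which is positive semi-definite. Put $\sigma^2\coloneqq\tr V$. The Gaussian Poincar\'e inequality in $z$ gives $\sigma^2\ge1$.

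Since $\zeta(t)=t^2\int_0^1(1-\tau)e^{\tau t}\dif\tau$, the ratio $t\zeta'(t)/\zeta(t)$ is at most $2$ for $t<0$ and is increasing for $t>0$. It equals $\nu(R)$ at $t=R^2$. Thus $t\zeta'(t)\le\nu(R)\zeta(t)$ for $|t|\le R^2$. The $k_1$ terms of $\xi(I)$ sum to a squared norm, and $k_2>0$. It follows that $\sigma^2\le\nu(R)$.

Let $Y\sim N(0,\sigma^2-1)$ be independent of $\bG$, and let $\Gamma$ be a $p\times m$ matrix with independent standard normal entries. By convexity,
\[
\xi(Q)+\sigma^2-1\ge\ip VQ,
\]
with equality at $Q=I$. At $Q=U^\top U'$, the two sides are the covariances of the processes $\bG(s_U)+Y$ and $\ip\Gamma{UV^{1/2}}$. By Slepian's inequality, $\sup_U\bG(s_U)+Y$ is stochastically smaller than $\sup_U\ip\Gamma{UV^{1/2}}$, which is at most $\sigma|\Gamma|$. For $\tau,u>0$, Jensen's inequality and the bound $2\tau\sigma|\Gamma|\le\tau^2\sigma^2\frac{1+u}u+\frac u{1+u}|\Gamma|^2$ give
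\[
\exp\Big\{\tau\,\bE\sup_U\bG(s_U)+\frac{\tau^2(\sigma^2-1)}2\Big\}\le\bE e^{\tau\sigma|\Gamma|}\le\exp\Big\{\frac{\tau^2\sigma^2(1+u)}{2u}\Big\}(1+u)^{pm/2}.
\]
That is,
\[
\bE\sup_U\bG(s_U)\le\frac\tau2\Big(1+\frac{\sigma^2}u\Big)+\frac{pm}{2\tau}\log(1+u).
\]
Optimizing over $\tau$ yields $\{\bE\sup_U\bG(s_U)\}^2\le pm(\sigma^2+u)\log(1+u)/u$. Now minimize over $u$.
\end{proof}

For the lower bound we quote two results on spin glasses. Part (a) is Theorem~1 of \citet{chensen2017}; the form \eqref{eq:CS} of the functional is that of \citet{jagannath2017}. Part (b) is the case of overlaps $0$ and $1$ in Corollary~1.7 of \citet{huang2023}.

\begin{proposition}\label{pro:SG}
Let $\xi(q)=\sum_{k\ge1}c_kq^k$ with $c_k\ge0$ and $0<\sum_k2^kc_k<\infty$. Let $H$ be the centered Gaussian field on the unit sphere of $\bR^p$ with covariance $\xi(\ip u{u'})$, and let $p\to\infty$.
\begin{enumerate}[(a)]
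\item $p^{-1/2}\max_uH(u)\Pkonv\cQ(\xi)$.
\item Suppose $c_1=0$, and fix $m\ge1$ and $\rho>0$. With probability tending to one there are unit vectors $u_1,\dots,u_m$ such that $|\ip{u_l}{u_{l'}}|\le\rho$ for $l\ne l'$, and $H(u_l)\ge\max_uH(u)-\rho\sqrt p$ for all $l$.
\end{enumerate}
\end{proposition}

By Gaussian concentration, (a) also holds in expectation. Adding a constant to $\xi$ does not change the expected maximum. This proves \eqref{eq:Delta1}.

\begin{lemma}\label{lem:lower}
For $r>0$ and $\xi(q)=\zeta(r^2q)/\zeta(r^2)$ we have $\cQ(\xi)^2=\kappa(r)$. Moreover, $\Delta_m\ge m\kappa(R_0)$.
\end{lemma}

\begin{proof}
We have $\xi'(0)=0$, $\xi(1)=1$ and $\xi'(1)=\nu(r)$. For $\omega(q)=\alpha\{1+u(1-q)\}$, the expression in braces in \eqref{eq:CS} equals
\[
\alpha\{\nu(r)+u\}+\frac{\log(1+u)}{\alpha u}.
\]
Its minimum over $\alpha,u>0$ is $2\sqrt{\kappa(r)}$, and it is attained because $\nu(r)>2$. Let $\omega$ be the minimizer and put $\Xi\coloneqq\xi''-\omega^{-2}$. The first-order conditions say that $\Xi$ is orthogonal on $[0,1]$ to all affine functions. Its sign is that of $\omega-(\xi'')^{-1/2}$, which is strictly concave. Hence $\Xi$ changes sign at exactly two points $q_1<q_2$, and it is positive between them.

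Let $\tilde\omega$ be any competitor in \eqref{eq:CS}. Subtract from it the affine function that agrees with it at $q_1$ and $q_2$. The difference is non-negative on $[q_1,q_2]$ and non-positive outside, so $\int\Xi\tilde\omega\ge0=\int\Xi\omega$. By convexity of $t\mapsto1/t$, the expression in braces at $\tilde\omega$ exceeds its value at $\omega$ by at least $\int\Xi(\tilde\omega-\omega)\ge0$. This proves the first claim.

For the second claim, let $\mu_1$ be a true atom of minimal norm. Take $\theta_l=(\mu_1,b_l)$ with $b_l$ equal to $R_0$ times the $l$th coordinate vector, and put $s=\sum_{l=1}^m\psi^\perp_{\theta_l}$. Since $\psi^{(0)}_{\mu_1}=\psi^{(1)}_{\mu_1}=0$, we have $\|s\|^2=mv$, where $v\coloneqq k_2(\mu_1,\mu_1)\zeta(R_0^2)$. Also,
\[
\bG(s_U)=\sqrt v\sum_{l=1}^mH(u_l),
\]
where the $u_l$ are the columns of $U$ and $H$ has covariance $\zeta(R_0^2\ip u{u'})/\zeta(R_0^2)$. Orthonormalize the vectors given by Proposition~\ref{pro:SG}(b). Each moves by $O(\rho)$, so by Lemma~\ref{lem:chain} the values of $H$ change by at most $C\sqrt{\rho p}$ in $L_1$. Letting $\rho\to0$ gives $\cE(s)\ge m\sqrt{v\kappa(R_0)}$. Thus $\cE(s)^2/\|s\|^2\ge m\kappa(R_0)$.
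\end{proof}

\subsection{Proofs of Theorem~\ref{thm:MAIN} and Corollary~\ref{cor:test}}\label{sec:proofMAIN}

\begin{proof}[Proof of Theorem~\ref{thm:MAIN}]
Parts 1 and 2 were established in the previous section, so it remains to prove the convergence. Put
\[
\cC_1\coloneqq\{\Lambda\in\cC:\|s_\Lambda\|=1\},\qquad E_*\coloneqq\sup_{\Lambda\in\cC_1}\cE(s_\Lambda).
\]

\emph{Step 1: localization.} By \eqref{eq:Lip}, $Z_n(\Lambda_\gamma)\le CW_n$ for all $\gamma$. Proposition~\ref{pro:exp} then shows that, with probability at least $1-C/A-o(1)$, every distribution $\gamma'$ on $B_D$ with $\chi(\gamma')=A\eps$ has $\cL_n(\gamma')\le-A^2/4$. If $\tau=\chi(\gamma)/\eps>A$, apply this to $\gamma'=g_0+(A/\tau)(\gamma-g_0)$. By concavity of the logarithm, on the same event,
\begin{equation}\label{eq:loc}
\cL_n(\gamma)\le(\tau/A)\,\cL_n(\gamma')\le-A\tau/4 .
\end{equation}
Since $\cL_n(g_0)=0$, we may restrict the supremum in \eqref{eq:red} to $\chi(\gamma)\le A\eps$.

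\emph{Step 2: upper bound.} On that set, Proposition~\ref{pro:exp} gives $2\cL_n(\gamma)\le Z_n(\Lambda_\gamma)_+^2+o_\bP(1)$. We have $\|s_{\Lambda_\gamma}\|=1$ and $\|s_\Lambda\|\le C\|\Lambda\|_*$. So by Lemma~\ref{lem:cone}(i), each such $\Lambda_\gamma$ is within $o(1)$ of $\cC_1$, uniformly. By Lemma~\ref{lem:cone}(ii), $\cC_1$ lies in the closure of the set of all $\Lambda_\gamma$, and is therefore totally bounded. Apply Lemma~\ref{lem:univ} on a finite net of $\cC_1$, use \eqref{eq:Lip}, and let the mesh tend to zero. This yields $2L_n(K)/d\le E_*^2+o_\bP(1)$.

\emph{Step 3: lower bound.} Fix $\Lambda\in\cC_1$ with $\cE(s_\Lambda)>0$. Take $\gamma_t$ from Lemma~\ref{lem:cone}(ii) with $t=\cE(s_\Lambda)\eps$. Then $\chi(\gamma_t)/\eps\to\cE(s_\Lambda)$ and $\Lambda_{\gamma_t}\to\Lambda$. By Proposition~\ref{pro:exp}, \eqref{eq:Lip} and Lemma~\ref{lem:univ}, $2\cL_n(\gamma_t)\Pkonv\cE(s_\Lambda)^2$. Hence $2L_n(K)/d\Pkonv E_*^2$.

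\emph{Step 4: $E_*^2=J+\Delta_m$.} Write \eqref{eq:dec} as $s_\Lambda=t+s$, so that $\|t\|^2+\|s\|^2=1$. Let $t_1,\dots,t_J$ be an orthonormal basis of the span of the $\psi_{\mu_j}$. Then $t=t_0(y)+\sum_jt_j(y)\ip{v_j}z$ with $\sum_j|v_j|^2\le\|t\|^2$. Therefore
\[
\bG(t_U)=\bG(t_0)+\sum_j\ip{\Gamma_j}{Uv_j},
\]
with independent $\Gamma_j\sim N(0,I_p)$. It follows that $\cE(t)\le\sqrt J\,\|t\|$. After a rotation of $z$, the function $s$ depends on only $m$ coordinates of $z$, so $\cE(s)\le\sqrt{\Delta_m}\,\|s\|$. Subadditivity of $\cE$ and the Cauchy--Schwarz inequality give $E_*^2\le J+\Delta_m$.

Conversely, take $s$ as in \eqref{eq:Delta}, or $s=0$ if $m=0$. It depends on $z$ only through $z_1,\dots,z_m$. Put $t=J^{-1/2}\sum_jt_j(y)z_{m+j}$. By \eqref{eq:resid}, the $\Gamma_j$ are independent of the process $\bG(s_U)$. Choose the first $m$ columns of $U$ to maximize $\bG(s_U)$. Choose the remaining $J$ columns by projecting the $\Gamma_j$ onto the orthogonal complement of the first $m$ and orthonormalizing. This shows that
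\[
\cE(\alpha t+\alpha's)\ge\alpha\sqrt J+\alpha'\cE(s)\qquad\text{for }\alpha,\alpha'\ge0 .
\]
Maximizing over $\alpha^2+\alpha'^2=1$ and over $s$ gives $E_*^2\ge J+\Delta_m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:test}]
By Theorem~\ref{thm:MAIN}, $2\{L_n(J+m)-L_n(J)\}/d\Pkonv\Delta_m$, and $2m<m\kappa(R_0)\le\Delta_m\le m\kappa(R)$. This proves part 1, and settles the comparison of $J$ with larger orders in part 2.

If $\gamma$ has fewer than $J$ atoms, then a ball of fixed radius around some $\mu_j$ contains none of them. Lemma~\ref{lem:MCL} applied to a bump function gives $\chi(\gamma)\ge c$. By \eqref{eq:loc}, $L_n(K)/d\to-\infty$ in probability for $K<J$. So $\bP(\hat K<J)\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:NP}}

Here $\log n\ge c\sqrt d$, so $d=n^{o(1)}$. For $C$ large, the set
\[
\Omega\coloneqq\big\{x:\ |y|\le C\sqrt{\log n},\ \big||z|-\sqrt d\big|\le C\sqrt{\log n}\big\}
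\]
has $f_0$-probability at least $1-n^{-2}$. We may therefore assume that all $X_i$ lie in $\Omega$. For a mixing distribution $g$ we write $h\coloneqq f_g/f_0-1$.

\medskip\noindent\emph{Step 1: upper bound for $\lambda\le R$.} By \eqref{eq:env}, $L_n(\infty)\le C\sum_i(1+|X_i|)=O_\bP(n\sqrt d)$.

\medskip\noindent\emph{Step 2: upper bound for $\lambda>R$.} For $e\in\cP$ define
\[
S(\theta)\coloneqq\sqrt n\,\bG_n(\psi_\theta),\qquad S_e(\theta)\coloneqq\sqrt n\,\bG_n(e\psi_\theta).
\]
By \eqref{eq:env}, the derivatives of $\psi_\theta$ of order at most four, and their products with $e$, have bounded $L_2(f_0)$ norms. On $\Omega$ they are bounded by
\[
\beta_n\coloneqq\exp\big(R\sqrt d+C\sqrt{\log n}\big).
\]
Multiplying them by $\mathbf 1_\Omega$ changes their means by $O(1/n)$. Apply Lemma~\ref{lem:chain} to the truncated derivatives of order $k\le3$, indexed by $(\theta,v_1,\dots,v_k)$, with $\sigma=C$ and $\beta=C\beta_n$. Bounding the maximum over $e$ by a sum, we obtain
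\begin{equation}\label{eq:S}
\|S\|_{C^3}=O_\bP(b_n),\qquad\max_{e\in\cP}\|S_e\|_{C^3}=O_\bP(db_n),\qquad b_n\coloneqq\sqrt{nd}+d\beta_n .
\end{equation}
Since $\lambda>R$, we have $b_n\le n^{1-c}$ for large $n$. Lemma~\ref{lem:MCL} now gives, simultaneously for all $g$ and all $e\in\cP$,
\begin{align*}
\Big|\sum_ih(X_i)\Big|&=\Big|\int S\,\dif(g-g_0)\Big|\le C\sqrt d\,\|S\|_{C^2}\,\cM(g),\\
\Big|\sum_i(eh)(X_i)-n\int ef_g\Big|&=\Big|\int S_e\,\dif(g-g_0)\Big|\le o_\bP(n)\,\cM(g).
\end{align*}
We combine these bounds with the inequality behind the duality for mixture likelihoods \citep{lindsay1983}. For $|v|\le1/2$,
\[
\log(1+h)\le(1+h)(1+v)-1-\log(1+v)\le h+hv+v^2 .
\]
Given $g$, choose $e\in\cP\cup(-\cP)$ with $\int ef_g=\cM(g)$. Take $v=-\tau e(X_i)$, where $\tau\coloneqq A\sqrt d\,b_n/n$. Then $|v|\le1/2$ on $\Omega$ for large $n$. By Chebyshev's inequality and a union bound, $\max_e\sum_ie^2(X_i)\le Cn$ with probability tending to one. Consequently,
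\[
\ell_n(f_g)-\ell_n(f_0)\le\cM(g)\big\{C\sqrt d\,\|S\|_{C^2}-\tau n(1-o_\bP(1))\big\}+Cn\tau^2 .
\]
The expression in braces does not depend on $g$. By \eqref{eq:S} it is negative with probability arbitrarily close to one when $A$ is large. Hence
\[
L_n(\infty)=O_\bP(db_n^2/n)=O_\bP(d^2+d^3\beta_n^2/n).
\]
This is the required upper bound for $R<\lambda\le2R$, and it is $O_\bP(d^2)$ for $\lambda>2R$.

\medskip\noindent\emph{Step 3: lower bound for $\lambda<2R$.} Fix $\delta>0$ with $\lambda<2(R-\delta)$ and put $F_n\coloneqq e^{(R-\delta)\sqrt d}$. Let $\theta_i\coloneqq(0,Rz_i/|z_i|)$. For $X_i\in\Omega$ and large $n$,
\[
\psi_{\theta_i}(X_i)\ge e^{R|z_i|-R|y_i|-R^2/2}\ge F_n .
\]
For a small constant $c_0\in(0,1/2)$, define
\[
w\coloneqq c_0\min(1,F_n/n),\qquad N\coloneqq\Big\lfloor\frac{c_0}4\min(n,F_n^2/n)\Big\rfloor,\qquad g\coloneqq(1-w)g_0+\frac wN\sum_{i\le N}\delta_{\theta_i}.
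\]
Then $N\to\infty$ and $nw^2\sim4c_0N$. For $i\le N$ we have $1+h(X_i)\ge wF_n/N\ge4$.

Given $X_1,\dots,X_N$, the variables $h(X_i)$, $i>N$, are i.i.d.\ and centered. They are at least $-1/2$ and, by \eqref{eq:env}, have fourth moments at most $Cw^4$. Since $\log(1+h)\ge h-h^2$ for $h\ge-1/2$, Chebyshev's inequality gives
\[
L_n(\infty)\ge N\log4-Cnw^2-O_\bP(\sqrt n\,w)
\]
with probability tending to one. For $c_0$ small, the right-hand side exceeds $N$ with probability tending to one. As $(\log N)/\sqrt d\to\min\{\lambda,2(R-\delta)-\lambda\}$, letting $\delta\to0$ gives the lower bound.

For $\lambda\ge2R$, the lower bound in part 1 follows from $L_n(\infty)\ge L_n(J)$ and Theorem~\ref{thm:MAIN}.

\medskip\noindent\emph{Step 4: lower bound in part 2.} Let $\lambda>2R$, so that $b_n=O(\sqrt{nd})$. Put
\[
Y\coloneqq n^{-1/2}\nabla_b^2S(\mu_1)=n^{-1/2}\sum_i\psi_{\mu_1}(y_i)(z_iz_i^\top-I_p).
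\]
By \eqref{eq:S}, $\|Y\|_{\mathrm{op}}=O_\bP(\sqrt d)$. A variance calculation gives $\tr Y=O_\bP(\sqrt d)$. The off-diagonal entries of $Y$ have variance at least one and bounded fourth moments. Squares of two such entries with disjoint indices have covariance $O(1/n)$. By Chebyshev's inequality, $|Y|^2\ge d^2/2$ with probability tending to one.

On the event $\|Y\|_{\mathrm{op}}\le A\sqrt d$, the matrix
\[
\Sigma\coloneqq c_0n^{-1/2}(A\sqrt d\,I_p+Y)
\]
is positive semi-definite. It satisfies $n|\Sigma|^2\le4c_0^2A^2d^2$ and $r^2\coloneqq\tr\Sigma\le n^{-1/2+o(1)}$. Let $b$ be a symmetric random vector with $|b|=r$ and covariance $\Sigma$; one supported on the eigenvectors of $\Sigma$ will do. Obtain $g$ from $g_0$ by replacing $\delta_{\mu_1}$ with the law of $(\mu_1,b)$. This is supported on $B_d$ for large $n$.

Taylor's theorem for $S$, together with \eqref{eq:S}, gives
\[
\sum_ih(X_i)=\frac{\pi_1\sqrt n}2\ip Y\Sigma+O(r^3\|S\|_{C^3})=\frac{\pi_1c_0}2\big(|Y|^2+A\sqrt d\,\tr Y\big)+o_\bP(1).
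\]
This is at least $\pi_1c_0d^2/5$, except on an event of vanishing probability.

Since $\pi_1\psi_{\mu_1}\le1$, on $\Omega$ we also have
\[
|h(x)|\le\tfrac12|\ip{zz^\top-I_p}\Sigma|+n^{-3/4+o(1)}=o(1).
\]
The empirical second moment matrix of the entries of $zz^\top-I_p$ is within $O_\bP(d^2/\sqrt n)=o_\bP(1)$ of its expectation in Frobenius norm. Hence, with probability tending to one, $\sum_i\ip{z_iz_i^\top-I_p}\Sigma^2\le3n|\Sigma|^2$ for all symmetric $\Sigma$. It follows that $\sum_ih^2(X_i)\le6c_0^2A^2d^2+o(1)$.

Take $c_0=\pi_1/(60A^2)$ and use $\log(1+h)\ge h-h^2$ again. We obtain $L_n(\infty)\ge\pi_1c_0d^2/10-o(1)$, on an event whose probability is arbitrarily close to one when $A$ is large. This completes the proof. \hfill$\Box$

\end{document}
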